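\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\im}{{\rm Im\,}}
\newcommand{\re}{{\rm Re\,}}
\newcommand{\supp}{{\rm supp\,}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\QED}{\mbox{\rule[-1.5pt]{6pt}{10pt}}}
\newtheorem{claim}{Claim}
\newtheorem{theorem}[claim]{Theorem}
\newtheorem{lemma}[claim]{Lemma}
\newtheorem{corollary}[claim]{Corollary}
\newtheorem{remark}[claim]{Remark}

\begin{document}

\noindent
{\Large\bf Absolutely continuous spectrum for borderline potentials}
\vspace{8mm}

\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
{\small {\bf Abstract.} We study $-\Delta+V$ in $L^2(\R^d)$, $d\ge2$, with a real potential restricted only by its size. If $|V|^d+V^2(1+|x|)^{2-d}$ is integrable, the absolutely continuous spectrum fills the positive halfline; in the plane this covers every square integrable potential. The result is sharp. For $d\ge3$ there are potentials in $L^d$ with purely singular continuous positive spectrum, and they remain generic if the $L^d$ norms over dyadic shells are required to be summable with any power greater than two. We conclude that bounded $L^p$ potentials always preserve the absolutely continuous spectrum if and only if $p<d$ or $p=d=2$.}
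\vspace{8mm}

\noindent
In one dimension it is well understood how slowly a potential may decay without destroying the absolutely continuous spectrum. Deift and Killip \cite{DK} proved that square integrability is enough, while sparse or random potentials from $L^p$ with $p>2$ can make the spectrum singular \cite{Pe,KLS}.

The higher-dimensional question appears in Simon's list of open problems \cite{Si3}, with the suggested condition $\int V^2(1+|x|)^{1-d}dx<\infty$. This would include $L^p$ for $2\le p<2d$. Progress has been made for potentials which are random \cite{Bo}, or oscillate \cite{De,Pr}, or have a controlled negative part or negative spectrum \cite{LNS,Sa}. If nothing but the size of $V$ is known, the best results we are aware of come from scattering theory. Cook's method \cite[Sec.~XI.4]{RS} applies when $\int V^2(1+|x|)^{2-d+\epsilon}dx<\infty$, which for $d\ge3$ covers bounded potentials from $L^p$ with $p<d$. The theorem of Ionescu and Schlag \cite{IS} reaches $p=(d+1)/2$, that is, $p=3/2$ in the plane.

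In this letter we locate the borderline. We first prove that the absolutely continuous spectrum survives in a class which contains long-range potentials. Then we show that it can disappear immediately outside this class, in particular for $p=d\ge3$.

We write $x=r\theta$ with $\theta$ in the unit sphere $S$, put $\nu:=(d-1)/2$, and denote by $\av{\cdot}$ the mean value over $S$. All potentials are real, and $H_V:=-\Delta+V$. In the first part we assume that
\begin{description}
\item{\em (v1)} $\;V\in L^d(\R^d)$,
\item{\em (v2)} $\;\int V^2(1+|x|)^{2-d}\,dx<\infty$.
\end{description}
For $d=2$ the two conditions coincide. By {\em (v1)} the potential is relatively compact, so $H_V$ is self-adjoint on $H^2(\R^d)$ and $\sigma_{ess}(H_V)=[0,\infty)$.

\begin{theorem}\label{ac}
Let $d\ge2$ and assume (v1,2). Then the absolutely continuous spectrum of $H_V$ is essentially supported by $[0,\infty)$.
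\end{theorem}

As in \cite{Ki,De}, we continue a far-field amplitude to complex momenta and use subharmonicity. The difference is that we average its {\em logarithm} over directions, and estimate this mean by its values on the imaginary axis.

Fix $0<\kappa_1<\kappa_2$ and let $\kappa\in[\kappa_1,\kappa_2]$. In the next two lemmas the positive constants $c,C,r_0$ are independent of $\kappa$ and of the potential. For $\theta\in S$ put $\xi(\omega):=(1-\theta\cdot\omega)/2$ and consider the operator
$$
h_\theta:=-r^{-2}\Delta_S+\kappa^2\left(\xi-\tfrac12\xi^2\right)
$$
in $L^2(S)$ with the normalized measure.

\begin{lemma}\label{sphere}
We have $h_\theta\ge\kappa\nu/r-2\nu^2/r^2$. If $r\ge r_0$ and $v$ is a real function on $S$ with $|v|\le\kappa_1^2$, then $b_\theta:=\inf\sigma(h_\theta+v)-\inf\sigma(h_\theta)$ satisfies
$$
|\av{b}-\av{v}|+\av{b^2}\le C\left(r\av{v^2}+r^{d-1}\av{|v|^d}\right).
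$$
\end{lemma}
{\em Proof:} The positive function $g=e^{-\kappa r\xi}$ obeys $h_\theta g=[\kappa\nu(1-2\xi)/r+\kappa^2\xi^2/2]\,g$, which gives the first claim.

The potential of $h_\theta$ has a single nondegenerate minimum. By the harmonic approximation \cite{HS}, the two lowest eigenvalues are $\kappa(\nu+o(1))/r$ and $\kappa(\nu+1+o(1))/r$ as $\kappa r\to\infty$. Hence on the orthogonal complement of the normalized ground state $\psi_\theta$ we have
$$
h_\theta-\inf\sigma(h_\theta)\ge 2c_0B\,,\qquad B:=-r^{-2}\Delta_S+\xi+r^{-1},
$$
with some $c_0>0$. Let $\lambda_\theta$ be the least $\lambda\ge0$ such that $|v|\le c_0B+\lambda$, and put $m_\theta:=\av{v\psi_\theta^2}$, so that $|m_\theta|\le\|v\psi_\theta\|$. Take a unit vector whose component orthogonal to $\psi_\theta$ has norm $t$. On it, the form of $h_\theta+v-\inf\sigma(h_\theta)$ is at least $m_\theta-3t\|v\psi_\theta\|+c_0t^2/r-\lambda_\theta$. Thus
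\begin{equation}\label{pert}
0\le m_\theta-b_\theta\le Cr\|v\psi_\theta\|^2+\lambda_\theta\,.
\end{equation}
Since $\psi_\theta(\omega)$ depends only on $\theta\cdot\omega$, the means of $m_\theta$ and $\|v\psi_\theta\|^2$ are $\av v$ and $\av{v^2}$. Moreover, $b_\theta^2\le 2m_\theta^2+C(m_\theta-b_\theta)$ because $v$ is bounded. It remains to prove $\av\lambda\le C\mu(S)$, where $d\mu:=r^{d-1}|v|^d\,d\omega$.

If $\psi$ is supported in a cap $D$, the H\"older and Gagliardo--Nirenberg inequalities on the sphere of radius $r$ give
$$
\av{|v||\psi|^2}\le c_0r^{-2}\av{|\nabla\psi|^2+|\psi|^2}+C\mu(D)^{2/(d+1)}\av{|\psi|^2}\,.
$$
Let $D(\theta,\varrho)$ be the cap with centre $\theta$ and radius $\varrho$, and put $\varrho_j:=2^jMr^{-1/2}$. Take a finite partition of unity $\sum_{j\ge0}\chi_j^2=1$ with $\chi_j$ supported in $D(\theta,\varrho_j)$ and, for $j\ge1$, outside $D(\theta,\varrho_j/4)$. For a large fixed $M$ the localization error $r^{-2}\sum|\nabla\chi_j|^2$ is at most $1/(2r)$, so $B\ge\sum\chi_j(-r^{-2}\Delta_S+r^{-2}+c\varrho_j^2)\chi_j$. Consequently,
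$$
\lambda_\theta\le\max_j\left(C\mu(D(\theta,\varrho_j))^{2/(d+1)}-c\varrho_j^2\right)_+ .
$$
If $\lambda_\theta>0$, put $\varrho^2:=\varrho_j^2+\lambda_\theta$ with the maximizing $j$. Then $\lambda_\theta\le\varrho^2$ and $\varrho^{d+1}\le C\mu(D(\theta,\varrho))$. By the Vitali lemma we can select disjoint caps $D(\theta_i,\varrho_{(i)})$ from this family so that each cap of the family meets a selected one of at least half its radius. Therefore $\lambda_\theta\le4\sum_i\varrho_{(i)}^2{\bf 1}_{D(\theta_i,5\varrho_{(i)})}(\theta)$, and $\av\lambda\le C\sum_i\varrho_{(i)}^{d+1}\le C\mu(S)$. \quad\QED
\vspace{3mm}

Enlarge $r_0$ so that $r_0\ge3$ and $|\kappa\nu/r-2\nu^2/r^2|\le\kappa^2/8$ for $r\ge r_0$. Suppose for the moment that $V$ has compact support and
\begin{equation}\label{small}
|V|\le\kappa_1^2/8\,,\qquad V=0\;\;\mbox{for}\;\;r\le r_0\,.
\end{equation}
Fix a smooth nonzero $f\ge0$ supported in the unit ball, and let $\Pi:=\{k:\im k\ge0,\ \kappa_1\le|k|\le\kappa_2\}$. For $k\in\Pi$ the function $u_k:=(H_V-k^2)^{-1}f$, understood as a boundary value for real $k$, satisfies
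$$
u_k=e^{ikr}r^{-\nu}(a(k,\theta)+o(1))\,,\qquad\partial_ru_k=e^{ikr}r^{-\nu}(ik\,a(k,\theta)+o(1))
$$
as $r\to\infty$. The following facts are standard \cite{Ya}. The amplitude $a$ is continuous on $\Pi\times S$ and analytic in $k$ inside $\Pi$. The spectral measure of $f$ has the density $\pi^{-1}|k|\int_S|a(k,\theta)|^2d\theta$ at the energy $k^2>0$. Finally, $a(i\kappa,\theta)=c_\kappa\int fe_\theta$, where $c_\kappa>0$ depends only on $\kappa$ and $d$, and
$$
e_\theta:=e^{\kappa\theta\cdot x}-(H_V+\kappa^2)^{-1}Ve^{\kappa\theta\cdot x}.
$$
Since $u_{i\kappa}>0$ for every choice of $f\ge0$ with compact support, $e_\theta$ is nonnegative, and then positive by the Harnack inequality. Thus $a(i\kappa,\theta)>0$.

\begin{lemma}\label{amplitude}
Put $J:=\int_0^\infty\av{V(r\,\cdot)}\,dr$ and $N:=\int(|V|^d+V^2(1+|x|)^{2-d})\,dx$. Then
\begin{equation}\label{axis}
\left|\av{\log a(i\kappa,\cdot)}+J/2\kappa\right|\le C(1+N)\,,
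\end{equation}
and for $|k|=\kappa$ with $\delta:=\im k>0$ we have
\begin{equation}\label{arc}
\av{\log|a(k,\cdot)|}\le\frac\delta\kappa\av{\log a(i\kappa,\cdot)}+C-\frac12\log\delta\,.
\end{equation}
\end{lemma}
{\em Proof:} Write $u:=u_{i\kappa}$. By (\ref{small}) and the maximum principle, $c\le u\le C$ for $r\le3$, so $|\nabla\log u|\le C$ at $r=2$. For $r\ge2$ we average the equation $\Delta\log u+|\nabla\log u|^2=\kappa^2+V$ over $S$. By the Schwarz inequality, $y(r):=\av{\log u}+\kappa r+\nu\log r$ satisfies
$$
y''-2\kappa y'+y'^2+(\nu-\nu^2)r^{-2}\le\av V\,.
$$
Integration over $(2,\infty)$ gives $\av{\log a(i\kappa,\cdot)}=y(\infty)\ge-J/2\kappa-C$.

For the opposite bound fix $\theta$. Let $b_\theta(r)$ be the quantity of Lemma~\ref{sphere} for $v=V(r\,\cdot)$. Put $\beta:=\kappa^{-2}(\kappa\nu/r-2\nu^2/r^2+b_\theta(r))$ for $r\ge r_0$ and $\beta:=0$ otherwise. Then $|\beta|\le1/4$, so $\chi(r):=\int_0^r(\beta/2-\beta^2)$ obeys $2\chi'+3\chi'^2\le\beta$. We use the Agmon weight \cite{Ag} $\phi:=(r+\theta\cdot x)/2+\chi(r)$, for which
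$$
1-|\nabla\phi|^2=\xi-2\chi'(1-\xi)-\chi'^2\ge\xi-\tfrac12\xi^2-\beta\,.
$$
With $w:=e^{\kappa\phi}u$, integration by parts yields
$$
\int_{r<R}\left(|\nabla w|^2+(V+\kappa^2-\kappa^2|\nabla\phi|^2)w^2\right)-\int_{r=R}e^{2\kappa\phi}u\,\partial_ru=\int e^{2\kappa\phi}uf\le C\,.
$$
Each sphere contributes nonnegatively to the first integral, by the choice of $\beta$. The boundary term, with its sign, equals
$$
(\kappa+o(1))\,e^{2\kappa\chi(R)}\int_Se^{-2\kappa R\xi(\omega)}a(i\kappa,\omega)^2d\omega\ \ge\ c\,R^{-\nu}e^{2\kappa\chi(R)}a(i\kappa,\theta)^2
$$
for large $R$. Since $2\kappa\chi(R)\ge\nu\log R+\kappa^{-1}\int b_\theta\,dr-C\int b_\theta^2\,dr-C$, we get
$$
\log a(i\kappa,\theta)\le C-\frac1{2\kappa}\int_{r_0}^\infty b_\theta\,dr+C\int_{r_0}^\infty b_\theta^2\,dr\,.
$$
Averaging over $\theta$ and using Lemma~\ref{sphere} completes the proof of (\ref{axis}).

To prove (\ref{arc}) we build another weight from two positive solutions, cf.~\cite{Ag,DFP}. Let $\tilde u$ be the mean of $e_\theta/a(i\kappa,\theta)$ over $\theta$. Since $\int f\tilde u=1/c_\kappa$, the Harnack inequality gives $\tilde u\le C$ on $\supp f$. By Laplace's method, $\tilde u=(c'_\kappa+o(1))e^{\kappa r}r^{-\nu}/a(i\kappa,\theta)$ and $\partial_r\log\tilde u\to\kappa$ as $r\to\infty$, with $c'_\kappa>0$ independent of $V$. Now put
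$$
\phi:=\frac1{2\kappa}\log\frac{\tilde u}u\,,\qquad g:=(u\tilde u)^{1/2},\qquad w:=e^{-ik\phi}u_k\,.
$$
Then $\phi\le C$ on $\supp f$, and $\Delta g/g\le V+\kappa^2-\kappa^2|\nabla\phi|^2$ everywhere. At infinity we have $\partial_r\phi\to1$, $\partial_r\log g\to0$ and $\partial_rw=o(r^{-\nu})$. The equation for $u_k$ gives
\begin{align*}
\re\Big(\frac ik\,\bar we^{-ik\phi}f\Big)&=\frac\delta{\kappa^2}\left(|\nabla w|^2+(V+\kappa^2-\kappa^2|\nabla\phi|^2)|w|^2\right)\\
&\quad+{\rm div}\Big(|w|^2\nabla\phi-\re\Big(\frac ik\,\bar w\nabla w\Big)\Big).
\end{align*}
Integrate over $r<R$. The integral of the first bracket on the right is at least $\int_{r=R}|w|^2\partial_r\log g=o(1)$. The left side contributes at most $C\|u_k\|\le C/\delta$. Letting $R\to\infty$ we obtain
$$
\av{|a(k,\cdot)|^2a(i\kappa,\cdot)^{-2\delta/\kappa}}\le C/\delta\,,
$$
and (\ref{arc}) follows from Jensen's inequality. \quad\QED
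\vspace{3mm}

\noindent
{\em Proof of Theorem~\ref{ac}:} Let $V_0$ be the restriction of $V$ to the set where $|V|>\kappa_1^2/8$ or $r\le r_0$. By {\em (v1)}, $V_0\in L^1$. Both $V$ and $V-V_0$ belong to the Kato class, so their heat kernels have Gaussian bounds \cite{Si1}. Hence $|V_0|^{1/2}e^{-H}$ is Hilbert--Schmidt for $H=H_V$ and $H=H_{V-V_0}$. The two operators have the same domain, and their difference is trace class between spectral projections of bounded intervals. By Birman's theorem \cite[Thm.~XI.10]{RS} their absolutely continuous parts are unitarily equivalent. We may therefore assume (\ref{small}).

Apply Lemma~\ref{amplitude} to $V_n:=V{\bf 1}_{r<n}$, for which $N$ is bounded uniformly in $n$. The function
$$
\av{\log|a(k,\cdot)|}+\frac{J\,\im k}{2|k|^2}
$$
is upper semicontinuous on $\Pi$ and subharmonic inside. It is at least $-C$ at $i(\kappa_1+\kappa_2)/2$, and at most $C-\frac12\log\im k$ on the two arcs. On the real segments it is at most $\frac12\log\mu_n'(k^2)+C$, where $\mu_n$ is the spectral measure of $f$ for $H_{V_n}$. Hence
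$$
\int_{\kappa_1^2}^{\kappa_2^2}\log\mu_n'\,d\varpi\ge-C
$$
uniformly in $n$, where $\varpi$ comes from the harmonic measure and has a bounded density, positive inside the interval.

We finish as in \cite{DK}. Let $F\subset(\kappa_1^2,\kappa_2^2)$ be compact and of positive measure. The integral over the complement of $F$ is at most $C\|f\|^2$, so Jensen's inequality on $F$ gives $\inf_n\mu_n(F)>0$. The $\mu_n$ converge weakly to the spectral measure $\mu$ of $f$ for $H_V$, whence $\mu(F)\ge\limsup\mu_n(F)>0$. This forces $\mu'>0$ a.e.\ in the interval, and $\kappa_1,\kappa_2$ were arbitrary. \quad\QED
\vspace{3mm}

To see how far this result can be pushed, introduce the shells $\Lambda_0:=\{r<1\}$ and $\Lambda_j:=\{2^{j-1}\le r<2^j\}$, and the norms
$$
\|V\|_{p,\sigma}:=\Big(\sum_{j\ge0}\|V\|_{L^p(\Lambda_j)}^\sigma\Big)^{1/\sigma}.
$$
Thus $\|V\|_{p,p}=\|V\|_p$, and by H\"older's inequality $\|V\|_{d,2}<\infty$ implies {\em (v1,2)}. Let $X_{p,\sigma}$ be the Banach space of continuous potentials which vanish at infinity and have finite norm $\|V\|_X:=\|V\|_\infty+\|V\|_{p,\sigma}$.

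\begin{theorem}\label{sc}
Let $p\ge d\ge2$ and $p,\sigma\in(2,\infty)$. For all $V$ from a dense $G_\delta$ subset of $X_{p,\sigma}$, the spectrum of $H_V$ in $(0,\infty)$ is purely singular continuous.
\end{theorem}

The idea is to imitate a distant reflecting sphere by a potential of small norm. An outgoing wave can be sent back through a bundle of weakly guiding loops. For $p=d$, however, their norm is small only if they occupy a small solid angle. We therefore first concentrate the wave into such an angle by a sequence of weak gratings.

We need some standard scattering theory. Put $K_V:=(H_V)_+^{1/2}$, and for $A\in L^2(\R_+\times S)$ define the outgoing and incoming pulses
$$
(P^\pm_\tau A)(r\theta):=(2\pi)^{-1/2}r^{-\nu}\int_0^\infty e^{\pm ik(r-\tau)}A(k,\theta)\,dk\,.
$$
The maps $P^\pm_\tau$ are contractions into $L^2(\R^d)$. By stationary phase, $e^{\mp i\tau K_0}g-P_\tau^\pm A\to0$ as $\tau\to\infty$ if $A=e^{\mp i\pi\nu/2}k^\nu\hat g(\pm k\theta)$. For $V\in C_0^\infty$ the wave operators are complete and obey the invariance principle, the positive spectrum is purely absolutely continuous, and the scattering matrix differs from the identity by a compact operator \cite{RS,Ya}. Hence
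$$
\Omega_V^\pm:=\mbox{s-}\!\lim_{\tau\to\infty}e^{\pm i\tau K_V}P_\tau^\pm
$$
map $L^2(\R_+\times S)$ unitarily onto $(\ker K_V)^\perp$ and carry multiplication by $k$ into $K_V$. The operator $(\Omega_V^+)^*\Omega_V^-$ acts at each $k$ as a unitary $\Sigma(k)$ on $L^2(S)$. It is a compact perturbation of a multiple of the antipodal map, so it has pure point spectrum. Note also that $\Omega_V^-\bar A=\overline{\Omega_V^+A}$.

Our approximate solutions will be stationary, and the next lemma turns them into moving pulses. Consider a region of $\R^d$ with a longitudinal coordinate $s$ and transverse coordinates $y$. We identify its $L^2$ space with $L^2(ds\,dy)$ by absorbing the square root of the Jacobian. Let $I\subset(0,\infty)$ be a compact interval and
$$
\Theta(s,k):=ks+\int_0^sq(t,k)\,dt\,,
$$
where $q$ is real and smooth, vanishes for $k\notin I$, and $|\partial_k^jq|\le1/2$ for $j\le5$.

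\begin{lemma}\label{pulse}
Let $V\in C_0^\infty$. Let $u_k(x)$ be smooth in $(k,x)$, vanish for $k\notin I$, and be supported in a compact part of the region. Write $(H_V-k^2)u_k=e^{i\Theta}\rho$, and let $\rho_n$ be the supremum of $\|\partial_k^j\rho(s,\cdot,k)\|_{L^2(dy)}$ over $|s-n|\le1$, $k\in I$, $j\le2$. Then $\psi(\tau):=\int e^{-i\Theta(\tau,k)}u_k\,dk$ satisfies
$$
\left\|\psi(\tau_2)-e^{-i[\Theta(\tau_2,K_V)-\Theta(\tau_1,K_V)]}\psi(\tau_1)\right\|\le C\sum_{n\in\mathbb Z}\frac{\rho_n}{1+{\rm dist}(n,[\tau_1,\tau_2])}\,,
$$
with $C$ depending only on $I$.
\end{lemma}
{\em Proof:} Put $g(k):=k+q(\tau,k)$ and $F(k):=e^{-i\Theta(\tau,k)}(H_V-k^2)u_k$. Then
$$
g(K_V)\psi(\tau)-i\psi'(\tau)=\int Q(k)F(k)\,dk\,,
$$
where $Q(k)$ is the function $E\mapsto(g(E_+^{1/2})-g(k))/(E-k^2)$ of $H_V$. Near $I$ it is bounded together with four $k$-derivatives. Hence $Q(k)=\int e^{ikt}\hat Q(t)\,dt$ on $I$, with $\|\hat Q(t)\|\le C(1+|t|)^{-4}$.

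The $k$-derivative of $\Theta(s,k)-\Theta(\tau,k)$ has modulus at least $|s-\tau|/2$, and the next two are $\OO(|s-\tau|)$. Two integrations by parts give
$$
\Big\|\int e^{ikt}F(k)\,dk\Big\|\le C(1+|t|)^2\sum_n\rho_n(1+|n-\tau|)^{-2}.
$$
Integrate in $t$ and apply Duhamel's formula. \quad\QED
\vspace{3mm}

We shall use this for $u_k=e^{i\Theta}a$ with $a$ and $\partial_sa$ bounded in $L^2(dy)$ together with two $k$-derivatives. The same integration by parts then shows that the slice of $\psi(\tau)$ at $s$ has norm $\OO((1+|s-\tau|)^{-2})$. Moreover, cutting $u_k$ off over a unit interval at a distance $D$ from $[\tau_1,\tau_2]$ adds only $\OO(1/D)$ to the error.

\begin{lemma}\label{grating}
Let $V\in C_0^\infty$, $\delta>0$, and let finitely many $A\in C_0^\infty(\R_+\times S)$ be given. There are $W\in C_0^\infty$ with $\|W\|_X<\delta$, a real $\omega\in C_0^\infty(\R_+)$, and a continuous $G\ge0$ on $S$ with $\av{G^2}\le2$ and $|\supp G|<\delta$, such that for all the given $A$
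$$
\left\|\Omega_V^\pm A-e^{\pm i\omega(K_{V+W})}\Omega_{V+W}^\pm(GA)\right\|<\delta\,.
$$
\end{lemma}
{\em Proof:} By complex conjugation it suffices to treat the upper sign. Let $I$ contain the $k$-supports. Denote by $\vartheta$ the polar angle on $S$ and put $e(\varphi):=\sqrt2\cos\varphi$. For a real $\chi\in C_0^\infty(\R_+)$, $\epsilon>0$ and a large integer $m$, define
$$
W_m(r\theta):=\epsilon\,m^2r^{-2}\chi(m^2/r)\,e(m\vartheta)\,.
$$
Let $F(t,\varphi,k)$, $t\ge0$, $\varphi\in\T$, solve
$$
2ik\,\partial_tF-\partial_\varphi^2F+\epsilon\chi(t)e(\varphi)F=0\,,\qquad F=1\;\mbox{ for large }t\,,
$$
and put $F_m(k,\theta):=F(0,m\vartheta,k)$. We claim that for every $A\in L^2(I\times S)$,
\begin{equation}\label{step}
\Omega^+_{V+W_m}(F_mA)\to\Omega_V^+A\qquad\mbox{as}\quad m\to\infty\,.
\end{equation}
By density we may take $A$ smooth and vanishing near the poles. Apply Lemma~\ref{pulse} with $s=r$ and $q=0$ to
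$$
u_k=(2\pi)^{-1/2}r^{-\nu}e^{ikr}A(k,\theta)F(m^2/r,m\vartheta,k)\,,
$$
cut off near $r=\tau_1/2$ and $r=2\tau_2$, with $\tau_1$ large. Since $|\nabla_S\vartheta|=1$, the terms of order $m^2/r^2$ cancel. What remains is $\OO(r^{-2})$, plus $\OO(mr^{-2})$ in the region $r\ge cm^2$. This is $\OO(r^{-3/2})$ uniformly in $m$. Letting $\tau_2\to\infty$ we find, for large $m$,
$$
\Omega^+_{V+W_m}(F_mA)=e^{i\tau_1K_{V+W_m}}P^+_{\tau_1}A+\OO(\tau_1^{-1/2})\,.
$$
Since $\|W_m\|_\infty\to0$, the limits $m\to\infty$ and then $\tau_1\to\infty$ prove (\ref{step}).

Perturbation theory gives $F(0,\cdot,k)=1+\epsilon b(k)e+\epsilon^2F_2(\cdot,k)+\OO(\epsilon^3)$ uniformly on $I$, where
$$
b(k)=\frac1{2ik}\int_0^\infty\chi(t)e^{-it/2k}dt\,.
$$
As $\chi$ varies, these functions are dense in $C(I;\mathbb C)$. Otherwise there would be a nonzero complex measure, compactly supported in $(0,\infty)$, whose Fourier transform has vanishing real part for $t>0$, and by analyticity for all $t$. This is impossible, since the measure and its reflection have disjoint supports. So we can make $b$ uniformly close to $1$.

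Compare $F(0,\cdot,k)$ with $g:=(1+\epsilon e)(1+\epsilon^2)^{-1/2}$. Both are unit vectors in $L^2(\T)$ with the normalized measure; in particular, $2\re\int F_2=-|b|^2$. Therefore
$$
\int_\T gF(0,\cdot,k)=1+\epsilon^2\left(-\tfrac12|b(k)-1|^2+i\omega_0(k)\right)+\OO(\epsilon^3)
$$
with a smooth real $\omega_0$. Take $\epsilon=(T/n)^{1/2}$ and form the $n$-fold tensor powers on $\T^n$, as in Kakutani's theory of product measures \cite{Ka}. As $n\to\infty$, uniformly on $I$,
$$
\left\|F(0,\cdot,k)^{\otimes n}-e^{iT\omega_0(k)}g^{\otimes n}\right\|^2\le T|b(k)-1|^2+o(1)\,,\qquad\int g^{\otimes n}\to e^{-T/2}.
$$
The last integral bounds both the measure of $\{g^{\otimes n}\ge1\}$ and the squared distance between $g^{\otimes n}$ and $(g^{\otimes n}-1)_+$.

Choose $T$ large, then $\chi$ so that $T|b-1|^2$ is small, then $n$ large, and finally $m_1\ll m_2\ll\dots\ll m_n$. Put $W:=\sum W_{m_j}$, take $\omega=T\omega_0$ on $I$, and let
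$$
G(\theta):=\Big(\prod_{j=1}^ng(m_j\vartheta)-1\Big)_+ .
$$
By the Riemann--Lebesgue lemma, $(m_1\vartheta,\dots,m_n\vartheta)$ becomes uniformly distributed on $\T^n$ in the iterated limit, with respect to any integrable density. Together with $n$ applications of (\ref{step}), this gives the required approximation and the properties of $G$.

Finally, each $W_{m_j}$ is $\OO(\epsilon/r)$ and occupies a bounded number of shells, different for different $j$. Since $p\ge d$, we get $\|W\|_X\le C_\chi T^{1/2}n^{1/\sigma-1/2}$, which is small because $\sigma>2$. \quad\QED
\vspace{3mm}

Next we construct the reflector. Call $A(k,\theta)$ {\em admissible} if it is continuous together with all its $k$-derivatives, and put $\|A\|_*^2:=\int_S\|A(\cdot,\theta)\|_{C^2}^2\,d\theta$.

\begin{lemma}\label{loops}
For any $I$ and $\delta>0$ there is a constant $M$ with the following property. Let $V\in C_0^\infty$, let $O\subset S$ be open, and let finitely many admissible $A$ be supported in $({\rm int}\,I)\times O$. Then there are $W_n\in C_0^\infty$ with $\|W_n\|_\infty\to0$ and $\|W_n\|_{p,\sigma}\le M|O|^{1/p}$, numbers $L_n\to\infty$, and smooth real $\Theta_n$ with $|\Theta_n'/L_n-1|\le1/2$, such that for all the given $A$
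$$
\limsup_{n\to\infty}\left\|e^{-i\Theta_n(K_{V+W_n})}\Omega_V^+A-\Omega_V^-A\right\|\le\delta\|A\|_*\,.
$$
\end{lemma}
{\em Proof:} Our assumptions imply $2p-d+1>3$. We can thus fix $\beta,\beta'\in(0,1/3)$ with
$$
\eta:=\beta(2p-d+1)-\beta'(d-1)-1>0\,.
$$
The construction has small parameters $\epsilon,\alpha$ and large parameters $\lambda,R,L$, chosen in this order. The first three depend only on $I$ and $\delta$. The sequence is obtained by letting $R\to\infty$, with $L$ sufficiently large for each $R$; the symbol $o(1)$ refers to this limit.

{\em The transverse mode.} Let $Q:=(-\frac12,\frac12)^{d-1}$. Take a smooth $g\ge0$ on $\R^{d-1}$ which vanishes exactly on $(1-2\epsilon)\overline Q$ and equals $|Y|$ for large $|Y|$. Put $\Phi:=e^{-\lambda g}$ and $U:=\Delta\Phi/\Phi$. For large $|Y|$ we have $U=\lambda^2-\lambda(d-2)/|Y|$. Hence zero is a simple isolated eigenvalue of $-\Delta+U$. The reduced resolvent preserves the Schwartz space, as one sees by iterating the equation with $(-\Delta+\lambda^2)^{-1}$.

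Fix $N$ with $(N+1)(1-3\beta)\ge2$. The Rayleigh--Schr\"odinger recursion gives polynomials $\Phi_z=\Phi+z\Phi_1+\dots+z^N\Phi_N$ and $\mu(z)$, real and with $\mu(0)=0$, such that in the Schwartz space
\begin{equation}\label{RS}
(-\Delta+U+zY_1-\mu(z))\Phi_z=\OO(z^{N+1})\,.
\end{equation}
We also fix $\zeta,\zeta_1\in C_0^\infty(Q)$ with values in $[0,1]$, such that $\zeta=1$ on $(1-\epsilon)Q$ and $\zeta_1=1$ on $\supp\zeta$.

{\em The loops.} Put $h:=(\alpha/R)^{1/2}$ and consider the cone
$$
\mathcal C:=\{x:\ |x_1|<hx_d\,,\ |x_i|<hx_d/2\ \mbox{ for }1<i<d\}\,.
$$
Draw in the $(x_1,x_d)$ plane a smooth simple loop of unit length, symmetric under $x_1\mapsto-x_1$, as follows. Its first third runs from the origin along the ray $x_1=hx_d/2$, its middle third lies in $\mathcal C\cap\{r\ge1/3\}$, and its last third returns along the mirror ray. Dilate the loop by $L$. Let $s\in[0,L]$ be the arc length, $\gamma(s)$ the curvature, and $y\in\R^{d-1}$ the normal coordinates, with $y_1$ in the plane of the loop.

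Fix a smooth $\ell_0$, symmetric about $\frac12$, with $\ell_0(t)=t$ on $[0,\frac13]$ and $\frac13\le\ell_0\le\frac12$ on $[\frac13,\frac23]$. For $R\le s\le L-R$ put
$$
\ell:=L\ell_0(s/L)\,,\quad w:=hR\,(\ell/R)^\beta,\quad\xi:=(\ell/R)^{\beta'},\quad Y:=y/w\,.
$$
The potential of the loop is $w^{-2}U(Y)\zeta_1(Y/\xi)$, switched on smoothly over $R\le\ell\le R+1$. We have $w\xi\le h\ell$ everywhere and $w\xi=o(L)$ in the bend. So for large $R$ and $L$ this potential is supported in an embedded tube inside $\mathcal C$.

As $h\to0$, disjoint rotated copies of $\mathcal C$ can cover $S$ up to measure $o(1)$: cut $S$ into nearly flat pieces and use a slightly dilated grid in each. Keep the copies which meet the angular supports of the given $A$, and denote their axes by $\theta_j$. For small $h$ they lie over $O$, so their number is at most $C|O|h^{1-d}$. Let $W$ be the sum of their loop potentials.

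Clearly $W$ vanishes for $r<R$ and $\|W\|_\infty=\OO(1/R)$. The part of $W$ with $2^iR\le\ell\le2^{i+1}R$ meets a bounded number of shells, and the integral of $|W|^p$ over it is at most
$$
C\|U\|_\infty^p|O|h^{1-d}\,w^{-2p}(w\xi)^{d-1}\ell\ \le\ C\|U\|_\infty^p|O|\,\alpha^{-p}R^{d-p}2^{-i\eta}.
$$
Since $p\ge d$, summation gives $\|W\|_{p,\sigma}\le M|O|^{1/p}$, with $M$ depending only on $\epsilon,\alpha,\lambda$.

{\em Propagation along a loop.} In the tube, $-\Delta$ becomes $-\partial_s(1-\gamma y_1)^{-2}\partial_s-\Delta_y$ plus a potential of size $\OO(L^{-2})$ supported in the bend \cite{ES}.% local remainder constants in the bend may depend on R
Put $z:=2k^2\gamma w^3$, and let $q:=-\mu(z)/(2kw^2)$, cut off smoothly in $k$ outside the supports of the $A$. For large $L$ this $q$ is allowed in Lemma~\ref{pulse}. We try $e^{i\Theta}a$ with
$$
a:=w^{-\nu}e^{ikww'|Y|^2/2}f\,,\qquad f(s,Y):=\zeta(Y/\xi)\Phi_z(Y)\,.
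$$
A direct computation gives the lens identity
\begin{equation}\label{lens}
(-2ik\partial_s-\Delta_y)a=w^{-\nu}e^{ikww'|Y|^2/2}\left(-2ik\partial_s-w^{-2}\Delta_Y+k^2ww''|Y|^2\right)f\,,
\end{equation}
where $\partial_s$ on the right is taken at fixed $Y$. Note that $|ww'|\le Cw^2/\ell\le C\alpha$.

On the straight parts $z=q=0$. The residual consists of the term with $ww''$, the derivatives of $\zeta(Y/\xi)$, and $-\partial_s^2a$. For large $\lambda$ it is bounded in $L^2(dy)$, together with two $k$-derivatives, by
$$
Cw^2\ell^{-2}+C_\epsilon w^{-2}e^{-c_\epsilon\lambda\xi}+C_{\epsilon,\lambda}\ell^{-2}.
$$
Its sum over unit intervals is at most $C\alpha+C_\epsilon\alpha^{-1}e^{-c_\epsilon\lambda/2}+o(1)$. We choose $\lambda$ so that the middle term is below $\alpha$.

In the middle third we allow the constants to depend on everything but $L$. There $w\asymp L^\beta$, $z=\OO(L^{3\beta-1})$, both $\gamma w$ and $q$ are $\OO(L^{\beta-1})$, and each $s$-derivative gains a factor $1/L$. Expanding $(1-\gamma y_1)^{-2}$, we find that the residual is
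$$
\left(-2ik\partial_s-\Delta_y+w^{-2}U+2k^2\gamma y_1+2kq\right)a+\OO(L^{2\beta-2})\,.
$$
Here $2k^2\gamma y_1+2kq=w^{-2}(zY_1-\mu(z))$. By (\ref{RS}) and (\ref{lens}), what is left is $\OO(L^{3\beta-2})$, the largest term being $\partial_s\Phi_z$. Its sum over the middle third is $\OO(L^{3\beta-1})=o(1)$.

Cut $e^{i\Theta}a$ off over $R+1\le\ell\le R+2$. Multiply it by $(2\pi)^{-1/2}h^\nu A(k,\theta_j)$ in the $j$-th loop, and sum over $j$. Do the same with its mirror image, which runs through each loop in the opposite direction. Let $\psi(\tau)$ be the sum of the two resulting pulses, and put $\tau_1:=R+R^{1/2}$, $\tau_2:=L-\tau_1$. The tubes are disjoint, and $\sum_jh^{d-1}\|A(\cdot,\theta_j)\|_{C^2}^2\to\frac12\|A\|_*^2$. Hence Lemma~\ref{pulse} gives, with $K:=K_{V+W}$,
\begin{equation}\label{around}
\left\|\psi(\tau_2)-e^{-i[\Theta(\tau_2,K)-\Theta(\tau_1,K)]}\psi(\tau_1)\right\|\le C\alpha\|A\|_*+o(1)\,.
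\end{equation}

{\em Entrance and exit.} We have $P^+_{\tau_1}A=r^{-\nu}B(r-\tau_1,\theta)$, where $B(t,\theta)$ and $\partial_tB(t,\theta)$ are bounded by $C(1+|t|)^{-2}\|A(\cdot,\theta)\|_{C^2}$. The slices of $\psi(\tau_1)$ decay in the same way, so it suffices to compare the two functions for bounded $s-\tau_1$. There, on both legs of the $j$-th loop,
$$
w=(1+o(1))hR\,,\quad\xi=1+o(1)\,,\quad r=s+\OO(\alpha)\,,\quad\theta=\theta_j+\OO(h)\,,
$$
and the quadratic phase in $a$ is $\OO(\alpha)$. So, up to a total error $C\alpha\|A\|_*+o(1)$, on these legs $P^+_{\tau_1}A$ equals $R^{-\nu}B(s-\tau_1,\theta_j)$, and $\psi(\tau_1)$ equals the same function times $(\zeta\Phi)(y/hR)$.

The last factor lies in $[0,1]$ and equals one on all but a fraction $\OO(\epsilon)+o(1)$ of the cross section of each cone. The same comparison holds at $\tau_2$, with the direction of motion reversed. Thus
\begin{equation}\label{match}
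\|\psi(\tau_1)-P^+_{\tau_1}A\|+\|\psi(\tau_2)-P^-_{\tau_1}A\|\le C(\epsilon^{1/2}+\alpha)\|A\|_*+o(1)\,.
\end{equation}

It remains to check the free flight,
\begin{equation}\label{free}
e^{\mp i\tau_1K}\Omega_V^\pm A-P^\pm_{\tau_1}A\to0\,.
\end{equation}
By density and conjugation we may take a smooth $A$ and the upper sign. Apply Lemma~\ref{pulse} on $[\tau_0,\tau_1]$ to $(2\pi)^{-1/2}r^{-\nu}e^{ikr}A$, cut off near $r=\tau_0/2$ and $r=R+2R^{1/2}$. The error is $\OO(\tau_0^{-1}+R^{-1/2}+R^{1/2}\|W\|_\infty)$. Now let $R\to\infty$ and then $\tau_0\to\infty$.

Combining (\ref{around})--(\ref{free}) and taking $\epsilon,\alpha$ small proves the lemma with $\Theta_n(k)=\Theta(L,k)$ and $L_n=L$. \quad\QED
\vspace{3mm}

\noindent
{\em Proof of Theorem~\ref{sc}:} Fix $V\in C_0^\infty$, finitely many $A\in C_0^\infty(\R_+\times S)$ with $k$-supports inside $I$, and $\delta>0$. Let $M$ be the constant of Lemma~\ref{loops}. Apply Lemma~\ref{grating} with a tolerance $\delta_1\le\delta$ such that $M\delta_1^{1/p}\le\delta$. Then apply Lemma~\ref{loops} to $V+W$ and the functions $GA$, with $O\supset\supp G$ of measure less than $\delta_1$.

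Since $\av{G^2}\le2$, the norms $\|GA\|_*$ are bounded independently of $\delta$ and $\delta_1$. Also, $e^{i\omega(K_{V+W+W_n})}\to e^{i\omega(K_{V+W})}$ strongly. Hence, for large $n$, the function $e^{-i(\Theta_n+2\omega)}$ of $K_{V+W+W_n}$ maps $\Omega_V^+A$ to $\Omega_V^-A$ up to $\OO(\delta)$.

A diagonal argument now yields $V_n\to V$ in $X_{p,\sigma}$, numbers $L_n\to\infty$, and phases, again called $\Theta_n$, with $L_n/3\le\Theta_n'\le2L_n$, such that
$$
U_n:=e^{-i\Theta_n(K_{V_n})}\to U:=\Omega_V^-(\Omega_V^+)^*
$$
strongly on $(\ker K_V)^\perp$. Since $U$ is unitary on this subspace, all integer powers converge there too. So for $f\perp\ker K_V$, the joint spectral measure of $(K_{V_n},U_n)$ in the state $f$ converges weakly on $[0,\infty)\times\T$ to that of $(K_V,U)$.

The limit is singular with respect to the product measure, because every $\Sigma(k)$ has pure point spectrum. Given $\epsilon>0$, there is therefore a finite union $Z$ of bounded open rectangles, of total area less than $\epsilon$, which carries more than $\|f\|^2-\epsilon$ of its mass. For large $n$ the open set
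$$
O_n:=\{k:\ (k,e^{-i\Theta_n(k)})\in Z\}
$$
then carries more than $\|f\|^2-\epsilon$ of the spectral measure of $K_{V_n}$. Counting the windings of $e^{-i\Theta_n}$ gives $|O_n|\le6\epsilon+o(1)$. For $f\in\ker K_V$, the spectral measure of $K_{V_n}$ concentrates at zero.

We have shown that for any $f\in L^2(\R^d)$ and $\delta>0$ the set
$$
\left\{V:\ \|{\bf 1}_{\R\setminus O}(K_V)f\|<\delta\ \mbox{ for some open }O\subset\R\mbox{ with }|O|<\delta\right\}
$$
is dense in $X_{p,\sigma}$. It is open by the weak continuity of spectral measures. Intersect these sets over $\delta=2^{-n}$ and a countable dense family of $f$. By the Baire theorem and the Borel--Cantelli lemma, we get a dense $G_\delta$ on which $K_V$, and hence $H_V$, has no absolutely continuous spectrum.

This category argument is that of \cite{Si2}. By Theorem~1.1 of the same paper, the potentials giving no eigenvalue in a fixed closed set form a $G_\delta$ as well. For the sets $[1/n,n]$ it contains $C_0^\infty$ and is thus dense. Intersecting once more completes the proof. \quad\QED
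\vspace{3mm}

Together the two theorems settle the question in the Lebesgue scale, and in its dyadic refinement at the critical exponent.

\begin{corollary}
(a) Let $d\ge2$ and $1\le p<\infty$. Then $\sigma_{ac}(H_V)=[0,\infty)$ for all bounded $V\in L^p(\R^d)$ {\em iff} $\,p<d$ or $p=d=2$. \\
(b) Let $d\ge3$ and $1\le\sigma<\infty$. Then $\sigma_{ac}(H_V)=[0,\infty)$ for all $V$ with $\|V\|_{d,\sigma}<\infty$ {\em iff} $\,\sigma\le2$.
\end{corollary}
{\em Proof:} In the affirmative cases {\em (v1,2)} follow from H\"older's inequality. All the others are covered by Theorem~\ref{sc}. \quad\QED

\begin{remark}
{\rm Taking $\sigma=p<2d$ in Theorem~\ref{sc}, we see that the condition suggested in \cite{Si3} is not sufficient. For $d\ge3$ the weight in {\em (v2)} cannot even be multiplied by $(\log(2+|x|))^{-\epsilon}$. Indeed, by H\"older's inequality every $V\in X_{d,\sigma}$ satisfies {\em (v1)} and this weakened condition if $\sigma>2$ is close enough to two. We do not know whether {\em (v1)} can be dropped from Theorem~\ref{ac} for bounded potentials when $d\ge3$.}
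\end{remark}

\end{document}
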